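% Claude. Autonomous unpublished manuscript
\documentstyle{amsppt}
\TagsOnRight
\NoBlackBoxes
\def\RR{\Bbb R} \def\ZZ{\Bbb Z} \def\CC{\Bbb C} \def\PP{\Bbb P}
\def\F{\Cal F} \def\OO{\Cal O}
\def\re{\operatorname{Re}} \def\ind{\operatorname{ind}}
\def\Hom{\operatorname{Hom}}

\topmatter
\title Varieties of general type which fibre over the circle\endtitle
\abstract
In every dimension $n\ge 8$ we construct a smooth complex projective
variety of general type which carries a closed real 1-form without
zeros, and hence fibres smoothly over the circle. This answers a
question of Corr\^ea, Koll\'ar, Schreieder and Wang. The construction
uses invariant 1-forms whose critical manifolds have no twisted
equivariant cohomology. It also gives a fourfold of general type with a
cohomology class all of whose twisted Novikov numbers vanish.
\endabstract
\endtopmatter

\document

In 2014 M.~Popa and C.~Schnell \cite{10} proved that every holomorphic
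1-form on a smooth complex projective variety of general type has a
zero. In this paper we show that this fails for closed real 1-forms. By
a theorem of Tischler \cite{14}, a closed manifold carries a closed
1-form without zeros if and only if it is a smooth fibre bundle over the
circle. So our problem is to find a variety of general type which is
such a bundle.

Kotschick \cite{9} conjectured that a compact K\"ahler manifold with a
nowhere vanishing closed real 1-form also has a nowhere vanishing
holomorphic 1-form. This holds for projective surfaces \cite{11} and
threefolds \cite{8}, so our problem has no solution in dimension at most
three. The conjecture was recently disproved by Schreieder and Wang
\cite{12} and by Corr\^ea, Koll\'ar, Schreieder and Wang \cite{3}; see
also \cite{4}. In \cite{3} the authors ask whether a smooth projective
variety {\it of general type} can admit a closed real 1-form without
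zeros. Our main theorem (Theorem 7) gives a positive answer in every
dimension $n\ge8$.

The strategy of looking for holomorphic maps with topologically
invisible singularities is that of \cite{3,12}. To obtain such
singularities on a variety of general type we use an idea of Braverman
and Farber \cite{1}. In their inequalities a critical manifold $Z$ is
counted by its {\it equivariant cohomology with coefficients in an
equivariant flat bundle}. If the group $G$ is finite and the bundle
comes from a representation $I$, this cohomology is
$\Hom_G(I^*,H^*(Z))$, cf. \cite{1, \S 8}. It vanishes when $Z$ is an
elliptic curve, $G$ acts on $Z$ by translations, and $I$ has no
invariant vectors.

We realize this situation for $G=\ZZ/p$, where $p=2,3$, and obtain
fourfolds $X_2$ and $X_3$ of general type. On $X_p$ the zeros of a
suitable holomorphic 1-form contribute only $p$-torsion to homology. On
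$X_2\times X_3$ they contribute nothing, and the $h$-cobordism theorem
removes them.

The fourfolds $X_p$ are related to the varieties of general type with
$\chi(\OO)=0$ found by Ein and Lazarsfeld \cite{5} and studied by Chen,
Debarre and Jiang \cite{2}. Unlike $\chi(\OO)$, the groups we need
depend on the choice of a smooth model. Cancelling torsion of coprime
orders in a product is the device by which Gorchinskiy and Orlov
\cite{6} constructed phantom categories.

As a by-product we find that the twisted Novikov numbers fail to detect
general type already in dimension four (Theorem 11).

\subheading{1. Conical functions}
Let $U$ be a connected smooth manifold without boundary, with a smooth
action of the multiplicative group $\RR_+$. We call a smooth function
$h:U\to\RR$ {\it homogeneous} if $h(tu)=t\,h(u)$, and we write
$$
U^+=\{h>0\},\qquad U^-=\{h<0\}.
$$
We call $h$ {\it conical} if, in addition, there is a smooth proper
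function $\rho:U\to[0,\infty)$ with $\rho(tu)=t^2\rho(u)$, such that
$dh\ne0$ wherever $\rho>0$. The set $\{\rho=0\}$ is then compact and
invariant, so $h$ vanishes on it.

Let $h'$ and $h''$ be homogeneous functions on $U'$ and $U''$. Then
$h=h'+h''$ is homogeneous on $U=U'\times U''$. If $h'$ and $h''$ are
conical, then so is $h$, with $\rho=\rho'+\rho''$. We will use the
following elementary form of the Thom--Sebastiani theorem: {\it the
inclusion
$$
U^-\ \subset\ \big((U')^-\times U''\big)\cup\big(U'\times (U'')^-\big)
\tag1
$$
is a homotopy equivalence.}

Indeed, the action identifies $(U')^-$ with $\{h'=-1\}\times\RR_+$, so
that $h'=-t$. The part of $(U')^-\times U''$ which lies in $U^-$ is
given by $t>\max(0,h'')$. Hence its inclusion into $(U')^-\times U''$ is
a homotopy equivalence. The same holds for the second open set in (1).
The intersection of the two open sets is contained in $U^-$, and the
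statement follows by gluing.

Thus the homology of $(U,U^-)$ is given by the K\"unneth formula for the
pairs $(U',(U')^-)$ and $(U'',(U'')^-)$. The same applies to $U^+$.

\proclaim{Definition}
Let $p$ be a prime. A conical function $h$ on $U$ is $p$-invisible if
$U$ is simply connected and all the groups $H_i(U,U^\pm;\ZZ)$ are
$p$-primary torsion groups.
\endproclaim

\subheading{2. Removing the critical points}
We recall the relative $h$-cobordism theorem of Smale \cite{13}. Let $W$
be a compact cobordism of dimension at least 6 between manifolds with
boundary $W_-$ and $W_+$, with a given product structure near its
lateral boundary. Suppose that $W$ is simply connected and that both
inclusions $W_\pm\subset W$ are homotopy equivalences. Then this product
structure extends to a diffeomorphism $W\cong W_-\times[0,1]$.

\proclaim{Lemma}
Let $h'$ be a $2$-invisible function on $U'$ and let $h''$ be a
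$3$-invisible function on $U''$. Suppose that $U=U'\times U''$ has
dimension at least $6$. Then for any $\delta>0$ there is a smooth
function $\tilde h:U\to\RR$ without critical points, which equals
$h=h'+h''$ outside a compact subset of $\{\rho<\delta\}$.
\endproclaim

\demo{Proof}
The tensor product and the torsion product of a 2-primary group with a
3-primary group vanish. By \S 1, we get $H_*(U,U^\pm;\ZZ)=0$.

The sets $(U')^-$ and $(U'')^-$ are nonempty and connected, because the
relative groups $H_0$ and $H_1$ are torsion. By (1) and van Kampen's
theorem, $\pi_1(U^-)$ is the pushout of the two projections
$$
\pi_1((U')^-)\ \longleftarrow\ \pi_1((U')^-)\times\pi_1((U'')^-)\
\longrightarrow\ \pi_1((U'')^-).
$$
This pushout is trivial. The same holds for $U^+$. Since $U$ is simply
connected, both inclusions $U^\pm\subset U$ are homotopy equivalences.

The vector field $R$ generating the action is transversal to the compact
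hypersurface $S=\{\rho=\delta\}$, and $dh(R)=h$. Since $dh\ne0$ along
$S$, zero is a regular value of $h|_S$. Choose $\varepsilon>0$ such that
$h|_S$ has no critical values in $[-\varepsilon,\varepsilon]$, and put
$$
W=\{\rho\le\delta,\ |h|\le\varepsilon\},\qquad
W_\pm=W\cap\{h=\pm\varepsilon\}.
$$
Then $W$ is a compact cobordism between $W_-$ and $W_+$, with lateral
boundary $W\cap S$. All critical points of $h$ lie in its interior.

The set $W$ is given by $\max(\sqrt{\rho/\delta},|h|/\varepsilon)\le1$,
so $U$ deformation retracts onto $W$ along the orbits. The projection
along the orbits $U^-\to S\cap\{h<0\}$ is a homotopy equivalence. It
maps $W_-$ homeomorphically onto $S\cap\{h\le-\varepsilon\}$, which is a
deformation retract of $S\cap\{h<0\}$. Thus $W_-\subset U^-$ is a
homotopy equivalence, and so is $W_+\subset U^+$. Hence $W$ is a simply
connected $h$-cobordism.

Near $\partial W$ choose a vector field $v$ with $dh(v)=1$, such that
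$d\rho(v)=0$ near $S$. It defines a product structure near the lateral
boundary, and compatible collars of $W_\pm$. Extend the product
structure to a diffeomorphism
$W\cong W_-\times[-\varepsilon,\varepsilon]$. By the uniqueness of
collars we may assume that it respects the collars of $W_\pm$. The
second coordinate then has no critical points and equals $h$ near
$\partial W$. Extending it by $h$ outside $W$, we obtain $\tilde h$.
\qed\enddemo

\subheading{3. A quotient singularity}
From now on $p$ is 2 or 3, $G=\ZZ/p$ and $\zeta=e^{2\pi i/p}$. Put
$$
Q=\CC^3/G,\qquad\text{where the generator acts by}\quad
(z_1,z_2,w)\mapsto(\zeta z_1,\zeta z_2,\zeta^{-1}w).\tag2
$$
The origin is the only singular point of $Q$. {\it The blow-up of its
maximal ideal is smooth, and is covered by Zariski open sets isomorphic
to $\CC^3$.}

For $p=2$ this blow-up is the total space of $\OO(-2)$ over $\PP^2$. For
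$p=3$ the maximal ideal is generated by $z_1w$, $z_2w$, $w^3$ and the
cubic monomials in $z_1,z_2$. The charts of the blow-up corresponding to
$z_1^3$, $z_1w$ and $w^3$ are affine spaces with coordinates
$$
(z_1^3,\ z_2/z_1,\ w/z_1^2),\qquad
(z_2/z_1,\ z_1^2/w,\ w^2/z_1),\qquad
(w^3,\ z_1/w^2,\ z_2/w^2).
$$
Two more charts are obtained by exchanging $z_1$ and $z_2$. The charts
of $z_1^2z_2$ and $z_1z_2^2$ are contained in the chart of $z_1^3$.

\subheading{4. The varieties $X_2$ and $X_3$}
Fix an elliptic curve $E=\CC/\Lambda$ and a subgroup $B\subset E$ of
order $p$. The line bundle $\OO(B)$ has degree $p$, so it is a $p$-th
power. Hence there is a cyclic covering $\pi:C\to E$ of degree $p$,
totally ramified over $B$ and unramified elsewhere. It has a deck
transformation $\gamma$ with the following property. Near the point over
any $b\in B$ there is a coordinate $x$ such that
$$
\pi(x)=b+x^p,\qquad \gamma(x)=\zeta x.\tag3
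$$

We define a threefold $V\subset C^m$, an abelian fourfold
$A\subset E^{m+1}$ and an automorphism $\tau$ of $V$. For $p=3$ let
$$
m=3,\qquad V=C^3,\qquad A=E^4,\qquad \tau=(1,\gamma,\gamma^2).
$$
For $p=2$ let
$$
\gather
m=4,\qquad V=\{c\in C^4:\ \pi(c_1)+\dots+\pi(c_4)=0\},\\
A=\{a\in E^5:\ a_1+\dots+a_4=0\},\qquad \tau=(1,1,\gamma,\gamma).
\endgather
$$
In both cases $\pi$ induces a finite surjective map $V\times C\to A$.
Put $A_0=A\cap B^{m+1}$.

The automorphism $\sigma=(\gamma,\dots,\gamma)$ of $V$ commutes with
$\tau$. Its fixed set $V_0$ is the finite set of points all of whose
coordinates are ramification points. Since $B$ is a subgroup, {\it for
$p=2$ every point of $V\setminus V_0$ has at least two coordinates which
are not ramification points.}

The variety $V$ is smooth outside $V_0$. By (3), near a point of $V_0$
it is the affine cone over the surface
$$
\Phi=\PP^2\quad(p=3),\qquad
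\Phi=\{x_1^2+x_2^2+x_3^2+x_4^2=0\}\subset\PP^3\quad(p=2),
$$
and $\sigma$ acts on this cone as the scalar $\zeta$. In particular, $V$
is normal. Every component of $V\times C$ maps onto $A$, while a point
of $A_0$ has only one preimage. Hence $V$ is irreducible.

Blow up the points of $V_0$ and let $N$ be the quotient of the result by
$\sigma$. Near each exceptional divisor the blow-up is the total space
of $\OO_\Phi(-1)$, and $N$ is the total space of $\OO_\Phi(-p)$. Thus
$N$ is a smooth projective threefold, and $\tau$ acts on it.

\proclaim{Definition}
Let $\bar X_p=(N\times C)/G$, where the generator of $G$ acts by
$(\tau,\gamma)$. The variety $X_p$ is the blow-up of $\bar X_p$ along
its reduced singular locus.
\endproclaim

The variety $X_p$ is projective, and it comes with a generically finite
surjective morphism $\alpha:X_p\to A$.

\subheading{5. The linear model}
Repeat the construction of \S 4, replacing $E$ by $\CC$, $B$ by $\{0\}$
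and $\pi$ by the map $x\mapsto x^p$. Then $A$ is replaced by its Lie
algebra $\frak a\subset\CC^{m+1}$, the threefold $N$ by the total space
$T$ of $\OO_\Phi(-p)$, and the last factor $C$ by a line $L$ with
coordinate $y$. We obtain varieties and proper maps
$$
U_p\ @>r>>\ \bar U_p=(T\times L)/G\ @>>>\ \frak a,
$$
where the second map is given by $a_i=x_i^p$ for $i\le m$ and
$a_{m+1}=y^p$. All the steps are local over $A$. So, by (3), {\it the
preimage in $X_p$ of a small ball around a point of $A_0$ is isomorphic,
over this ball, to the preimage in $U_p$ of a ball around
$0\in\frak a$.}

The automorphism $\tau$ has finitely many fixed points on $\Phi$. For
$p=3$ they are the three coordinate points. For $p=2$ use the
coordinates $x_1\pm ix_2$ and $x_3\pm ix_4$, in which $\Phi$ has the
equation $\xi_1\xi_2+\xi_3\xi_4=0$. The fixed points are then the four
coordinate points.

In both cases let $\xi$ be the coordinate which does not vanish at a
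given fixed point. The chart $\{\xi\ne0\}\subset\Phi$ is a plane $\CC^2$
on which $\tau$ acts linearly, with eigenvalues $\zeta$ and
$\zeta^{-1}$. Over this chart the invariant function $u=\xi^p$ is a
fibre coordinate on $T$. Hence each fixed point gives a Zariski open set
$$
\CC\times Q\ \subset\ \bar U_p,\tag4
$$
with coordinate $u$ on the first factor. The singular locus $\Sigma$ of
$\bar U_p$ is the disjoint union of the lines $\CC\times\{0\}$ in these
sets.

\proclaim{Lemma}
The varieties $U_p$ and $X_p$ are smooth, $U_p$ is simply connected, and
$X_p$ is of general type.
\endproclaim

\demo{Proof}
By (4) and \S 3, the variety $U_p$ is smooth and contains $\CC^4$ as a
dense Zariski open set. Hence it is simply connected. It also follows
that $X_p$ is smooth over a neighbourhood of $A_0$.

Consider a fixed point of $G$ in $N\times C$ which does not lie over
$A_0$. Its second coordinate is a ramification point. Its first
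coordinate is therefore the image of a point $c\in V\setminus V_0$,
fixed by some $\tau\sigma^j$. This element acts nontrivially on exactly
two of the $m$ factors, by $\gamma$ and by $\gamma^{-1}$. The
coordinates (3) on these two factors, together with a coordinate on a
third factor, are local coordinates on $V$ at $c$. Hence $\bar X_p$ is
locally isomorphic to $\CC\times Q$ here too, and $X_p$ is smooth.

Since $K_A$ is trivial, the ramification divisor $R_\alpha$ of $\alpha$
is a canonical divisor of $X_p$. Let $D\subset A$ be the sum of the
divisors $\{a_i\in B\}$, $1\le i\le m+1$; it is ample. We claim that
every prime component of $\alpha^*D$ occurs in $R_\alpha$. This is clear
for the components contracted by $\alpha$.

For the other components, note that $X_p$ maps birationally onto the
normal variety $(V\times C)/H$, which is finite over $A$. Here $H$ is
generated by $(\sigma,1)$ and $(\tau,\gamma)$. The map $V\times C\to A$
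is ramified along every divisor over $D$, since such a divisor is fixed
pointwise by $\gamma$ acting on one factor. The nontrivial elements of
$H$ fix only curves. So $(V\times C)/H\to A$ is also ramified along
every divisor over $D$, which proves the claim.

Thus $kR_\alpha\ge\alpha^*D$ for some $k$. The divisor $\alpha^*D$ is
big, and so $X_p$ is of general type.
\qed\enddemo

\subheading{6. Admissible 1-forms}
We call the holomorphic 1-form
$$
\omega=\alpha^*(\lambda_1da_1+\dots+\lambda_{m+1}da_{m+1})
$$
on $X_p$ {\it admissible} if the numbers $\lambda_i\in\CC$ are nonzero
and pairwise distinct.

{\it All zeros of an admissible form lie over $A_0$.} Indeed, let
$a\in A\setminus A_0$. There is a constant vector field
$v=\sum v_i\,\partial/\partial a_i$ on $A$ such that
$\sum\lambda_iv_i\ne0$, and $v_i=0$ whenever $a_i\in B$. For $p=3$ take
$\partial/\partial a_i$ with $a_i\notin B$. For $p=2$ take
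$\partial/\partial a_5$ if $a_5\notin B$. Otherwise there are $i<j\le4$
with $a_i,a_j\notin B$, and we take
$\partial/\partial a_i-\partial/\partial a_j$.

Over a small neighbourhood of $a$ the local flow of $v$ lifts to
$V\times C$, since it moves only unramified coordinates. The lift
commutes with $H$ and preserves $V_0\times C$. Hence it passes to
$N\times C$, to $\bar X_p$ and to $X_p$. The value of $\omega$ on the
lifted field is $\sum\lambda_iv_i\ne0$.

In the linear model $\omega=df$, where
$$
f=s+\lambda_{m+1}y^p,\qquad
s=\lambda_1x_1^p+\dots+\lambda_mx_m^p.\tag5
$$
By the same argument $df$ vanishes only over $0\in\frak a$. Let
$t\in\RR_+$ act on $U_p$ by multiplying all $x_i$ and $y$ by $t^{1/p}$.
A holomorphic 1-form has the same zeros as its real part. Hence {\it the
function $h=\re f$ on $U_p$ is conical}, with $\rho=\sum|a_i|^2$.

\proclaim{7. Theorem}
The product $X=X_2\times X_3$ is a smooth complex projective variety of
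general type of dimension $8$. If $\omega_2$ and $\omega_3$ are
admissible forms on $X_2$ and $X_3$, then the cohomology class of
$$
\theta=\re(\omega_2+\omega_3)
$$
contains a closed 1-form without zeros on $X$. For every $n\ge8$ there
is a smooth complex projective variety of general type of dimension $n$
which is a smooth fibre bundle over the circle.
\endproclaim

By \cite{10}, every holomorphic 1-form on these varieties has a zero.
The theorem leaves open the dimensions $4\le n\le7$. It also does not
address the separate question of \cite{3} about varieties with nef
canonical class.

The proof is given in \S 9. Its main part is the following computation.

\subheading{8. The equivariant cohomology of the critical set}
The polynomial $s$ in (5) is a $\tau$-invariant section of
$\OO_\Phi(p)$. Its zero set $F\subset\Phi$ is a smooth curve of genus
one. For $p=3$ it is a diagonal plane cubic with nonzero coefficients.
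For $p=2$ it is the intersection of the quadrics $\sum x_i^2=0$ and
$\sum\lambda_ix_i^2=0$, which is smooth because the $\lambda_i$ are
distinct.

The section $s$ does not vanish at the fixed points of $\tau$. Indeed,
for $p=3$ its values at the coordinate points are the $\lambda_i$. For
$p=2$ its values at $(1,\pm i,0,0)$ and $(0,0,1,\pm i)$ are
$\lambda_1-\lambda_2$ and $\lambda_3-\lambda_4$. So $\tau$ has no fixed
points on $F$. Hence {\it $G$ acts on $F$ by translations}, and it acts
trivially on the cohomology of $F$.

\proclaim{Lemma}
For an admissible form, the function $h=\re f$ on $U_p$ is
$p$-invisible.
\endproclaim

\demo{Proof}
We know that $h$ is conical and that $U_p$ is simply connected. It is
enough to show that $H^*(U_p,U_p^\pm;k)=0$ for every field $k$ of
characteristic different from $p$. Since $-\omega$ is also admissible,
we need only treat $U_p^-$. All cohomology below has coefficients in
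$k$.

We start on $T\times L$, where $h$ is the sum of the homogeneous
functions $\re s$ on $T$ and $\re(\lambda_{m+1}y^p)$ on $L$. The
function $s$ is linear on the fibres of $T\to\Phi$, and it vanishes
identically exactly on the fibres over $F$. So $T^-$ is a bundle of open
half-planes over $\Phi\setminus F$. Using the Thom isomorphism, we get
isomorphisms of $G$-modules
$$
H^i(T,T^-)\ \cong\ H^i(\Phi,\Phi\setminus F)\ \cong\ H^{i-2}(F).
$$
The set $L^-$ consists of $p$ sectors, which $G$ permutes cyclically.
Hence $H^*(L,L^-)$ is the representation $I=k[G]/k$, placed in degree
one. By (1),
$$
H^i\big(T\times L,(T\times L)^-\big)\ \cong\ H^{i-3}(F)\otimes I.
$$
Since $p$ is invertible in $k$, the cohomology of the quotient pair is
the $G$-invariant part:
$$
H^i(\bar U_p,\bar U_p^-)\ \cong\ \Hom_G\big(I^*,H^{i-3}(F)\big).\tag6
$$
This is the equivariant cohomology of $F$ twisted by $I$, as in
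\cite{1, formula (7)}. It vanishes, because $G$ acts trivially on
$H^*(F)$ and $I^G=0$.

It remains to see that the blow-up $r:U_p\to\bar U_p$ adds nothing. We
have $U_p^-=r^{-1}(\bar U_p^-)$, so there is a Leray spectral sequence
$$
H^i(\bar U_p,\bar U_p^-;R^jr_*k)\ \Longrightarrow\ H^{i+j}(U_p,U_p^-).
$$
The map $r$ is proper with connected fibres. Hence the row $j=0$ is (6),
and it vanishes. For $j>0$ the sheaf $R^jr_*k$ is supported on $\Sigma$.
It is constant on each line of $\Sigma$, because over (4) the map $r$ is
the product of the identity of $\CC$ with the blow-up of $Q$.

On such a line $f$ is a nonzero multiple of $u$, since $s$ does not
vanish at the fixed points of $\tau$. So $\bar U_p^-$ meets each line in
a half-plane. The cohomology of a plane relative to a half-plane is
zero. Hence the rows $j>0$ vanish as well.
\qed\enddemo

\subheading{9. Proof of Theorem 7}
By \S 5, $X$ is a smooth projective variety of general type of dimension
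8. It maps to the product of the two abelian fourfolds of \S 4. The form
$\theta$ vanishes only where both $\omega_2$ and $\omega_3$ vanish. By
\S 6, all its zeros lie over a finite set, namely the product of the two
sets $A_0$.

Choose small disjoint balls around the points of this set. By \S 5, the
preimage of each ball is identified with the subset $\{\rho<\delta\}$ of
$U_2\times U_3$. There $\theta=d(h_2+h_3)$, where $h_p$ is $p$-invisible
by \S 8. The lemma of \S 2 gives a function $\tilde h$ without critical
points, such that $\tilde h-h_2-h_3$ has compact support in
$\{\rho<\delta\}$.

Extend these differences by zero, and let $g:X\to\RR$ be their sum. The
closed form $\theta+dg$ equals $d\tilde h$ over each ball and equals
$\theta$ elsewhere. So it has no zeros.

By Tischler's theorem \cite{14}, $X$ is a smooth fibre bundle over the
circle. For $n>8$ take the product of $X$ with $n-8$ curves of genus
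two. \qed

\subheading{10. Novikov numbers in dimension four}
Let $\theta$ be a closed 1-form on a closed manifold, non-degenerate in
the sense of Bott, and let $\F$ be a complex flat vector bundle. The
Novikov number $\beta_i([\theta],\F)$ is the dimension, for generic
$t\in\RR$, of the $i$-th cohomology of $\F$ with the connection
$\nabla+t\theta$. Theorem 7 of \cite{1}, applied to the trivial group,
gives
$$
\beta_i([\theta],\F)\ \le\
\sum_Z\dim H^{i-\ind(Z)}\big(Z,\F|_Z\otimes o(Z)\big).\tag7
$$
Here $Z$ runs over the components of the zero set of $\theta$, and
$o(Z)$ is the orientation bundle of the negative normal bundle of $Z$.

The generic vanishing theorem of Green and Lazarsfeld \cite{7} is the
classical link between twisted cohomology and zeros of holomorphic
1-forms. The following statement shows that on a fourfold of general
type the Novikov numbers may miss these zeros altogether.

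\proclaim{11. Theorem}
Let $\omega$ be an admissible form on the fourfold of general type
$X_2$. Then $\theta=\re\omega$ is non-degenerate in the sense of Bott,
and $\beta_i([\theta],\F)=0$ for all $i$ and for every complex flat
vector bundle $\F$ over $X_2$.
\endproclaim

\demo{Proof}
By \S 6 we may look for the zeros in the linear model. The vector field
$\partial/\partial u$ on (4) lifts to $U_2$, and
$\partial f/\partial u\ne0$ on $r^{-1}(\Sigma)$. So the zeros lie
outside $r^{-1}(\Sigma)$, where $U_2$ is a free quotient of an open
subset of $T\times L$.

On $T\times L$ the critical set of $f$ is the curve $F$, lying in the
zero section of $T$ and in $\{y=0\}$. Near a point of $F$ we have
$f=uv+\lambda_5y^2$, where $u$ is a fibre coordinate on $T$ and $v$ is a
local equation of $F$ in $\Phi$. Hence $\theta$ is non-degenerate, and
each component $Z$ of its zero set is a copy of $F/G$, of index 3.

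Over $F$ the negative normal bundle is the sum of two bundles. The first
comes from $\re(uv)$ and projects isomorphically onto the normal bundle
of $F$ in $\Phi$, so it has a $G$-invariant orientation. The second is a
real line in $L$, which the generator of $G$ reverses. Thus $o(Z)$ is
the flat bundle associated with the sign representation of $G$. Since
$G$ acts trivially on $H^*(F)$, we get $H^*(Z,o(Z))=0$ with complex
coefficients.

Finally, $Z$ has a neighbourhood $\{\rho<\delta\}$ which is homotopy
equivalent to $U_2$, and hence is simply connected. So $\F|_Z$ is
trivial, and the right-hand side of (7) vanishes.
\qed\enddemo

\Refs

\ref\no 1\by M. Braverman and M. Farber
\paper Novikov inequalities with symmetry
\paperinfo arXiv preprint, June 1996\endref

\ref\no 2\by J. A. Chen, O. Debarre and Z. Jiang
\paper Varieties with vanishing holomorphic Euler characteristic
\jour J. Reine Angew. Math.\vol 691\yr 2014\pages 203--227\endref

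\ref\no 3\by M. Corr\^ea, J. Koll\'ar, S. Schreieder and B. Wang
\paper Invisible singularities in complex algebraic geometry
\paperinfo arXiv:2608.10973\endref

\ref\no 4\by M. Corr\^ea, J. Koll\'ar, S. Schreieder and B. Wang
\paper The topology of K\"ahler manifolds and 1-forms without zeros
\paperinfo arXiv:2610.04314\endref

\ref\no 5\by L. Ein and R. Lazarsfeld
\paper Singularities of theta divisors and the birational geometry of
irregular varieties
\jour J. Amer. Math. Soc.\vol 10\yr 1997\pages 243--258\endref

\ref\no 6\by S. Gorchinskiy and D. Orlov
\paper Geometric phantom categories
\jour Publ. Math. IH\'ES\vol 117\yr 2013\pages 329--349\endref

\ref\no 7\by M. Green and R. Lazarsfeld
\paper Deformation theory, generic vanishing theorems, and some
conjectures of Enriques, Catanese and Beauville
\jour Invent. Math.\vol 90\yr 1987\pages 389--407\endref

\ref\no 8\by F. Hao and S. Schreieder
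\paper Holomorphic one-forms without zeros on threefolds
\jour Geom. Topol.\vol 25\yr 2021\pages 409--444\endref

\ref\no 9\by D. Kotschick
\paper Holomorphic one-forms, fibrations over the circle, and
characteristic numbers of K\"ahler manifolds
\jour Math. Proc. Cambridge Philos. Soc.\vol 172\yr 2022
\pages 95--103\endref

\ref\no 10\by M. Popa and C. Schnell
\paper Kodaira dimension and zeros of holomorphic one-forms
\jour Ann. of Math.\vol 179\yr 2014\pages 1109--1120\endref

\ref\no 11\by S. Schreieder
\paper Zeros of holomorphic one-forms and topology of K\"ahler manifolds
\jour Int. Math. Res. Not.\yr 2021\pages 6169--6183\endref

\ref\no 12\by S. Schreieder and B. Wang
\paper Zeros of one-forms and the topology of algebraic maps
\paperinfo arXiv:2607.15102\endref

\ref\no 13\by S. Smale
\paper On the structure of manifolds
\jour Amer. J. Math.\vol 84\yr 1962\pages 387--399\endref

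\ref\no 14\by D. Tischler
\paper On fibering certain foliated manifolds over $S^1$
\jour Topology\vol 9\yr 1970\pages 153--154\endref

\endRefs
\enddocument
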